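# Salem properties of Liouville quantum gravity geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $\gamma\in(0,2)$, almost surely every geodesic of the $\gamma$-Liouville quantum gravity metric is a Salem set.

## 1. Introduction

The purpose of this paper is to show that the Fourier dimension of a Liouville quantum gravity (LQG) geodesic equals its Hausdorff dimension. We construct inside the geodesic a branching Cantor set of almost full dimension. We then estimate a measure on this set by the *vector-valued martingale method* and a *translation-cancellation* argument.

The known Salem theorems for random sets usually start from a Gaussian law or from a product of independent factors. A geodesic has neither description, since it minimizes a global functional of the field. Our argument creates the missing independence, and it does not require the value of the dimension.

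### 1.1. Liouville quantum gravity geodesics

Fix $\gamma\in(0,2)$. Let $h$ be a whole-plane Gaussian free field (GFF), and let $D=D_h$ be the $\gamma$-LQG metric on $\mathbb C$ constructed in [DDDF20, GM21]. For an open set $U$, write $D(u,v;U)$ for the infimum of the lengths of paths from $u$ to $v$ in $U$. There is a constant $\xi=\xi(\gamma)>0$ such that the following hold almost surely.

- **(M1)** $D$ is a length metric inducing the Euclidean topology, and closed $D$-balls are compact [DFGPS20]. Two fixed points are joined by exactly one geodesic [MQ20].
- **(M2)** For each fixed open $U$, the metric $D(\cdot,\cdot;U)$ is determined by $h|_U$.
- **(M3)** For every continuous $f$, the $D_{h+f}$-length of a path is the integral of $e^{\xi f}$ against its $D_h$-length.
- **(M4)** For fixed $y\in\mathbb C$ and $\rho>0$, the metrics $D_{h(y+\rho\,\cdot)}$ and $D_h(y+\rho\,\cdot,y+\rho\,\cdot)$ differ by a deterministic factor.

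Geodesics are taken non-constant and of unit speed, and are identified with their images. All dimensions are Euclidean.

Gwynne, Pfeffer and Sheffield [GPS22] proved that all geodesics from a fixed point have the same deterministic Hausdorff dimension $\Delta_\gamma$. Bhatia and Kavvadias [BK26] extended this to segments in the bulk of geodesics. One has $\Delta_\gamma<2$ by Miller and Qian [MQ20], and $\Delta_\gamma>1$ by Fan and Goswami [FG22]. No formula for $\Delta_\gamma$ is known.

### 1.2. Main result

Call a set $E\subset\mathbb C$ *$\alpha$-admissible* if some non-zero finite positive measure $\mu$ gives full mass to $E$ and satisfies
$$|\widehat\mu(\zeta)|=O(|\zeta|^{-\alpha/2}).$$
The Fourier dimension $\dim_{\mathcal F}E$ is the supremum of such $\alpha\in[0,2]$. For Borel sets one has $\dim_{\mathcal F}E\le\dim_{\mathcal H}E$, and $E$ is called *Salem* when equality holds.

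The problem of finding the Fourier dimension of natural random fractals goes back to Kahane [Kah85, Kah93]. It has been solved for Brownian images and level sets [Kah85], for the Brownian graph [FS18], and for various percolation and covering models [SS18, CFLQ25]. On the LQG side, it has been solved for the area measure and related chaos measures [LQT25, OV26], following [FJ19, GV23]. For LQG geodesics, to our knowledge, it was not known whether the Fourier dimension is positive.

**Theorem 1.1.** *For every $\gamma\in(0,2)$, almost surely, every $D_h$-geodesic $\Gamma$ is a Salem set:*
$$\dim_{\mathcal F}\Gamma=\dim_{\mathcal H}\Gamma .$$

The exceptional event does not depend on $\Gamma$. By the results above, the common value is $\Delta_\gamma$, but the proof does not use this.

### 1.3. Proof sketch and new ingredients

#### 1.3.1. The analytic tools

The vector-valued martingale method of Chen, Han, Qiu and Wang [CHQW24] bounds a weighted norm of $\widehat\mu$ through Pisier's martingale type inequality. Chen, Fu, Lin and Qiu [CFLQ25] combined it with the translation-cancellation trick, which bounds Fourier coefficients by an $L^1$-modulus of continuity.

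We use both tools in §2, applying the second to the offspring intensity of a branching process. Repeating the cancellation at every scale turns a modulus with no rate into polynomial decay. Hence absolute continuity is the only regularity we need from the GFF. For Salem sets built by random recursion under more explicit hypotheses, see [Blu96, SS18].

#### 1.3.2. New ingredients

**A: Independence given the crossing lengths.** Suppose that a small disc can be entered efficiently only through two points, its *gates*. The rest of the plane then sees the inside of the disc only through the distance between the gates. Given these distances, the insides of disjoint gated discs are independent. Nesting such discs produces a multi-type branching process.

**B: Creating gates without moving the geodesic.** We raise the field on both sides of a geodesic, leaving the geodesic and its length unchanged. Strong confluence shows that this creates gates. As the length is unchanged, the operation is compatible with the conditioning in A. It shows that the branching process has almost the full growth rate.

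Bump functions and absolute continuity were used to steer geodesics in [GM21, BK25]. Our passage from positive probability to probability one, in §6, follows the counting idea of Kesten's pattern theorem [Kes63].

### 1.4. Further discussions and remarks

The measures that we construct are adapted to the Euclidean dimension, and they live on Cantor subsets of the geodesic. This leaves two questions.

**Problem 1.** Determine the Fourier dimension of the $D_h$-length measure on a geodesic.

**Problem 2.** Decide whether boundaries of LQG metric balls are Salem sets.

*Notation.* $B(x,r)$ is an open Euclidean disc, $\mathbb D=B(0,1)$, and $|E|$ denotes area or cardinality. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on fixed parameters. Events that quantify over a path or a measure are analytic or co-analytic, hence universally measurable. Statements valid almost surely for each fixed center are used for almost every center, by Fubini's theorem.

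## 2. Fourier decay for branching constructions

Fix a measurable space $G$ of types, a finite set $\mathcal R\subset\{2^{-k}:k\ge1\}$ and an integer $N$. Consider a multi-type branching process in which each particle has at most $N$ children. The children are described by triples $(y_i,\rho_i,\tau_i)\in\mathbb D\times\mathcal R\times G$ with $B(y_i,\rho_i)\subset\mathbb D$.

The root occupies $\mathbb D$. If the particle $v$ occupies $B(x_v,r_v)$, its child $vi$ occupies $B(x_v+r_vy_i,r_v\rho_i)$. The *limit set* consists of the limits of $x_v$ along infinite lines of descent.

**Proposition 2.1.** *Let $0<\alpha<\beta<2$. Suppose that, for a parent of type $\tau$, the mean measure of the children has a density $k_\tau(y,\rho,\tau')$ with respect to a fixed measure $dy\otimes\lambda(d\rho,d\tau')$. Assume that*

1. *$Z(\tau):=\mathbb E_\tau\sum_i\rho_i^\beta\ge1$ for all $\tau\in G$;*
2. *$\displaystyle\omega(r):=\sup_{\tau\in G}\,\sup_{|u|\le r}\|k_\tau(\cdot+u,\cdot,\cdot)-k_\tau\|_{L^1(dy\otimes\lambda)}\to0$ as $r\to0$.*

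*Then there is $p_0>0$ such that, for every initial type, the limit set is $\alpha$-admissible with probability at least $p_0$.*

*Proof.* **Step 1: the measure.** Put $w_\varnothing=1$ and $w_{vi}=w_v\rho_i^\beta/Z(\tau_v)$. Then $w_v\le r_v^\beta$, and $W_n=\sum_{|v|=n}w_v$ is a martingale. Moreover
$$\mathbb E(W_{n+1}-W_n)^2\le N^2\,\mathbb E\sum_{|v|=n}w_v^2\le N^22^{-\beta n}.$$
So the limit $W$ has mean one and a second moment bounded uniformly in the initial type. Thus $\mathbb P_\tau(W>0)\ge p_0>0$.

Let $W^{(v)}$ be the corresponding limit for the subtree of $v$. Give mass $w_vW^{(v)}$ to the lines of descent through $v$, and let $\mu$ be the image measure on the limit set. The particles of a given radius have disjoint subtrees, so
$$\mathbb E\sum_{v:\,r_v=2^{-k}}w_v\le1. \tag{2.1}$$

**Step 2: translation-cancellation for the mean.** Let $m_\tau=\mathbb E_\tau\mu$, which is a probability measure. Conditioning on the first generation gives
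$$\widehat{m_\tau}(\zeta)=\frac1{Z(\tau)}\int\rho^\beta\,\widehat{m_{\tau'}}(\rho\zeta)\Big(\int e^{-2\pi i\zeta\cdot y}k_\tau(y,\rho,\tau')\,dy\Big)\lambda(d\rho,d\tau').$$
Translation by $u=\zeta/(2|\zeta|^2)$ changes the sign of the exponential. The inner integral therefore has modulus at most
$$\tfrac12\int|k_\tau(y+u,\rho,\tau')-k_\tau(y,\rho,\tau')|\,dy .$$
Set $\Phi(R)=\sup_\tau\sup_{|\zeta|\ge R}|\widehat{m_\tau}(\zeta)|$ and $\rho_*=\min\mathcal R$. We obtain
$$\Phi(R)\le\tfrac12\,\omega\big(1/(2R)\big)\,\Phi(\rho_*R).$$
By assumption 2, $\Phi(R)\le\rho_*\Phi(\rho_*R)$ for all large $R$. Since $\Phi\le1$, iteration gives
$$\sup_\tau|\widehat{m_\tau}(\zeta)|\lesssim\min(1,|\zeta|^{-1}). \tag{2.2}$$

**Step 3: the vector-valued martingale.** Choose $q\ge2$ with $q(1-\alpha/2)>2$ and $\alpha+4/q<\beta$. Let $\|\cdot\|$ be the norm of $L^q((1+|\zeta|)^{\alpha q/2}d\zeta)$.

Reveal the offspring of the vertices of the $N$-ary tree one at a time, in breadth-first order. Let $X_j(\zeta)$ be the conditional expectation of $\widehat\mu(\zeta)$ after $j$ steps. It equals
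$$\sum_vw_v\,e^{-2\pi i\zeta\cdot x_v}\,\widehat{m_{\tau_v}}(r_v\zeta),$$
summed over the known particles whose offspring are not yet revealed. The step at $v$ replaces one term by at most $N$ terms. By (2.2), its increment is $O\big(w_v\min(1,(r_v|\zeta|)^{-1})\big)$, and so has norm $O(w_vr_v^{-\alpha/2-2/q})$.

The space $L^q$ has martingale type 2 [Pis16, Chapter 10]. Together with $w_v\le r_v^\beta$ and (2.1), this yields
$$\sup_j\mathbb E\|X_j\|^2\lesssim1+\mathbb E\sum_vw_v^2r_v^{-\alpha-4/q}\le1+\sum_{k\ge0}2^{-k(\beta-\alpha-4/q)}<\infty.$$
For each $\zeta$, $X_j(\zeta)\to\widehat\mu(\zeta)$ almost surely. Fatou's lemma gives $\|\widehat\mu\|<\infty$ almost surely.

Finally, take $\varphi\in C_c^\infty$ equal to $1$ on $\overline{\mathbb D}$. Then $\widehat\mu=\widehat\mu*\widehat\varphi$, and Hölder's inequality gives $(1+|\zeta|)^{\alpha/2}|\widehat\mu(\zeta)|\lesssim\|\widehat\mu\|$. ∎

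## 3. Gated cells

### 3.1. Known facts

The additive constant in $h$ does not affect geodesics. We fix it by a circle average away from the discs being resampled. We use the following properties of the GFF.

- **(G1)** Modulo constants, the law of $h$ is invariant under $w\mapsto y+\rho w$.
- **(G2)** Given $h$ outside finitely many disjoint closed discs, its restrictions to these discs are independent. Each is a zero-boundary GFF plus a harmonic function determined by $h$ near the boundary circle. On a disc compactly contained in one of them, the conditional law of $h$ modulo constants is absolutely continuous with respect to its unconditional law.
- **(G3)** Let $f\in C_c^\infty$, and let $(\cdot,\cdot)_\nabla$ be the Dirichlet product. For any event $E$ concerning $h$ modulo constants,
$$\mathbb P(h\in E)=\mathbb E\big[\mathbf 1_E(h+f)\,e^{-(h,f)_\nabla-(f,f)_\nabla/2}\big].$$
- **(G4)** For every $\delta>0$ there are $p_1<1$ and $C$ with the following property. Suppose that each event $E_k$ has probability at least $p_1$ and is determined by $h$ modulo constants on $\{2^{-k}/5<|w-z|<4\cdot2^{-k}\}$. Then more than $\delta n$ of $E_0,\dots,E_{n-1}$ fail with probability at most $Ce^{-3n}$.

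The first three are standard. The last is [GM20, Lemma 3.1], applied to each residue class of $k$ modulo 6.

Our main external input is the following theorem.

**Strong confluence theorem** (Bhatia–Kavvadias [BK25, §1.1]). *Almost surely, the following hold for every geodesic $\Gamma:[0,T]\to\mathbb C$, all $0<t<t'<T$ and all $\varepsilon>0$.*

- **(C1)** *If geodesics $\Gamma_n$ converge to $\Gamma$ in the Hausdorff sense, then for large $n$ the symmetric difference of $\Gamma_n$ and $\Gamma$ lies within $D$-distance $\varepsilon$ of the endpoints of $\Gamma$.*
- **(C2)** *$\Gamma[t,t']$ is the only geodesic between its endpoints.*
- **(C3)** *Every geodesic from a point close enough to $\Gamma(t)$ to a point close enough to $\Gamma(t')$ contains $\Gamma[t+\varepsilon,t'-\varepsilon]$.*

By (C2) and the Arzelà–Ascoli theorem, the geodesics in (C3) converge to $\Gamma[t,t']$ as their endpoints converge.

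### 3.2. Cells, types and links

A *cell* is a triple $c=(y,\rho,\eta)$ with $y\in\mathbb C$, $\rho\in\{2^{-k}:k\ge0\}$ and $\eta\in\{2^{-j}:j\ge5\}$. The pair $(\rho,\eta)$ is its *shape*. Its disc, core and collar are
$$O_c=B(y,\rho),\qquad K_c=\overline{B(y,\eta\rho)},\qquad A_c=O_c\setminus K_c.$$
Put $C_c^-=\partial B(y,2\eta\rho)$ and $C_c^+=\partial B(y,3\rho/4)$. A *crossing* of $c$ is a path that joins these circles and otherwise stays strictly between them.

The cell is *gated* if there are points $a,b$ in the closed annulus between $C_c^-$ and $C_c^+$ such that
$$D(u,v;A_c)=\min_{g\in\{a,b\}}\big[D(u,g;A_c)+D(g,v;A_c)\big]\qquad(u\in C_c^+,\ v\in C_c^-). \tag{3.1}$$
The set of such pairs is compact. We call the lexicographically first pair the *gates*, and put $L_c=D(a,b;O_c)$. If $c$ is not gated, put $L_c=0$. Whether $c$ is gated, and its gates, depend only on $h|_{A_c}$ modulo constants.

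Let $g_c$ be the restriction to $\mathbb D$ of $h(y+\rho\,\cdot)$ minus the average of $h$ on $C_c^+$. The *type* $\tau_c$ consists of

- the number $\eta$;
- the restriction of $g_c$ to $\{\eta<|w|<1\}$;
- the distance between the rescaled gates, computed from $g_c$ in $\mathbb D$ (zero if $c$ is not gated).

By (M3) and (M4), once the collar field is known, this distance and $L_c$ determine each other. Let $\Pi(\tau,\cdot)$ be the conditional law of $g_c$ given $\tau_c=\tau$. By (G1), it does not depend on $y$ or $\rho$.

Let $\pi$ be the law of the type of $(0,1,\eta)$, where $\eta$ is independent of $h$ and $\mathbb P(\eta=2^{-j})=2^{4-j}$. The type of any fixed cell has a law absolutely continuous with respect to $\pi$.

A *link* is a triple $(U,a_0,b_0)$, where $U$ is a domain containing $a_0$ and $b_0$. Its *length* is $L_0=D(a_0,b_0;U)$. A *geodesic of the link* is a path in $U$ from $a_0$ to $b_0$ of length $L_0$. The *trace* of the link is
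$$\{z\in U:\ D(a_0,z;U)+D(z,b_0;U)=L_0\}.$$
A gated cell defines the link $(O_c,a,b)$.

A cell $c$ with $\overline{O_c}\subset U\setminus\{a_0,b_0\}$ is *on the link* $(U,a_0,b_0)$ if it is gated and, possibly after exchanging $a$ and $b$,
$$D(a_0,a;U)+L_c+D(b,b_0;U)=L_0. \tag{3.2}$$
In this case the triangle inequality shows that the trace of $c$ is contained in the trace of the link.

### 3.3. Independence given the crossing lengths

**Lemma 3.1.** *Let $c_1,\dots,c_m$ be fixed cells whose closed discs are disjoint and lie in a domain $U$. Let $\mathscr G$ be generated by $h$ outside the cores, by $L_{c_i}$ for the gated cells, and by $h|_{O_{c_i}}$ for the other cells.*

1. *$\mathscr G$ determines $D(x,x';U)$ for all $x,x'$ each of which is a gate or lies outside $\bigcup_iO_{c_i}$.*
2. *Given $\mathscr G$, the fields $g_{c_i}$ of the gated cells are independent, with laws $\Pi(\tau_{c_i},\cdot)$.*

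*Proof.* The second statement follows from (G2), because each additional conditioning concerns a single core.

For the first, let $U^\circ$ be $U$ with the cores of the gated cells removed. Form a weighted graph on $x$, $x'$ and the gates. Join all pairs of vertices with weights $D(\cdot,\cdot;U^\circ)$, and add an edge of weight $L_{c_i}$ between the gates of each gated $c_i$. The graph distance from $x$ to $x'$ is determined by $\mathscr G$, and it is at least $D(x,x';U)$.

Conversely, take a path from $x$ to $x'$ in $U$. It contains finitely many crossings of gated cells, with disjoint time interiors. By (3.1), we can replace each crossing by a path in the collar through a gate, at an arbitrarily small extra cost. Cut the new path at these visits to the gates.

Each resulting piece consists of a part of the original path containing no crossing, possibly extended at its ends by paths in collars. If a piece meets the core of a gated $c_i$, its original part cannot meet $C_{c_i}^+$. That piece then lies in $O_{c_i}$ and has gates of $c_i$ as its endpoints. Every other piece lies in $U^\circ$. So the length of the new path is at least the graph distance. ∎

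### 3.4. Creating gates along a geodesic

Fix a countable family $\mathcal D$ of non-negative functions in $C_c^\infty(\mathbb C)$ with the following property. For every continuous, compactly supported $F\ge0$, some $f\in\mathcal D$ satisfies $|f-F|\le1$ and $\operatorname{supp}f\subset\{F>0\}$. Rational combinations of a sequence of finer and finer partitions of unity give such a family.

A *modification* is a pair $(c,f)$, where $f\ge0$ is smooth and supported in $O_c$. It is *rational* if $c$ has a rational center and $f\in\mathcal D$. It *captures* a simple path $\Gamma$ if

- $f$ vanishes on $\Gamma$;
- $c$ is gated for $h+f$;
- both gates lie on $\Gamma$, and the arc of $\Gamma$ between them lies in $O_c$.

Suppose that $(c,f)$ captures a geodesic $P$ of a link, with $\overline{O_c}\subset U\setminus\{a_0,b_0\}$. Since $f\ge0$ and $f|_P=0$, we have the following.

> **(3.3)** For the field $h+f$, the path $P$ is still a geodesic of the link, the length of the link is unchanged, and $c$ is on the link.

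**Lemma 3.2.** *Almost surely, the following holds for every geodesic $\Gamma$, every point $x\in\Gamma$ other than its endpoints, and every neighborhood $W$ of $x$. Some rational modification $(c,f)$ with $\overline{O_c}\subset W$ captures $\Gamma$. Moreover, $x$ lies in the interior of $K_c$ and on the arc between the gates.*

*Proof.* **Step 1: choice of the cell.** Parametrize $\Gamma$ so that $\Gamma(0)=x$. We shorten $\Gamma$ and shrink $W$ so that $W$ avoids the discarded parts and the new endpoints. By (C2), we may then assume that $\Gamma$ is the only geodesic between its endpoints.

Choose successively $\rho$, $s>0$, $\eta$ and a rational $y$ such that
$$\overline{B(x,2\rho)}\subset W,\qquad \Gamma[-7s,7s]\subset B(x,\rho/8),$$
$$\Gamma\cap\overline{B(x,5\eta\rho)}\subset\Gamma(-s,s),\qquad|y-x|<\eta\rho.$$
Let $c=(y,\rho,\eta)$. The annulus $\Omega=\{4\eta\rho<|w-y|<\rho/4\}$ contains $\Gamma[s,7s]$ and $\Gamma[-7s,-s]$.

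Choose open neighborhoods $N_+$ of $\Gamma[3s,5s]$ and $N_-$ of $\Gamma[-5s,-3s]$, with disjoint closures in $\Omega$, such that
$$\overline{N_+}\cap\Gamma\subset\Gamma(2s,6s),\qquad\overline{N_-}\cap\Gamma\subset\Gamma(-6s,-2s).$$
Set $Y=\Gamma\cup\overline{N_+}\cup\overline{N_-}$.

A path in $Y$ joining the two boundary circles of $\Omega$ has one end in $\Gamma(-s,s)$ and the other in $\Gamma\setminus\Gamma[-7s,7s]$. It must therefore run through both of the arcs $\Gamma(s,2s)$ and $\Gamma(6s,7s)$, or through both of $\Gamma(-2s,-s)$ and $\Gamma(-7s,-6s)$.

**Step 2: the walls.** Let $\chi:\mathbb C\to[0,1]$ be continuous, equal to $1$ on $\Omega$, and supported in $\{3\eta\rho<|w-y|<\rho/2\}$. Put
$$F_n=\chi\cdot\big(nD(\cdot,Y)-1\big)_+ .$$
Choose $f_n\in\mathcal D$ with $|f_n-F_n|\le1$ and $\operatorname{supp}f_n\subset\{F_n>0\}$. Write $D_n=D_{h+f_n}(\cdot,\cdot;A_c)$. We claim that, for some $n$, the metric $D_n$ satisfies (3.1) with $a=\Gamma(-4s)$ and $b=\Gamma(4s)$.

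Suppose not. Then for each $n$ there are $u_n\in C_c^+$ and $v_n\in C_c^-$ violating (3.1). Choose a path $\sigma_n$ from $u_n$ to $v_n$ in $A_c$ whose $D_n$-length is within $1/n$ of $D_n(u_n,v_n)$. We may also require it to be strictly shorter than every such path through $a$ or $b$.

The $D_n$-lengths of these paths are bounded. Indeed, all $f_n$ vanish on $\Gamma$ and on fixed annular neighborhoods of $C_c^\pm$. So one can travel from $u_n$ to $\Gamma$, along a crossing contained in $\Gamma$, and then to $v_n$, at bounded cost.

Parametrize $\sigma_n$ by $D$-length and pass to a uniformly convergent subsequence, with limit $\sigma$. On compact subsets of $\Omega\setminus Y$, the functions $f_n$ tend uniformly to infinity. The length bound therefore forces $\sigma\cap\Omega\subset Y$. By Step 1 and symmetry, we may assume that $\sigma$ spends non-trivial closed time intervals in $\Gamma(s,2s)$ and in $\Gamma(6s,7s)$.

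The integral of $e^{\xi f_n(\sigma_n)}$ over each of these intervals is bounded. Along a further subsequence, we thus find points $w_n,w_n'$ of $\sigma_n$ with $f_n(w_n)$ and $f_n(w_n')$ bounded, and
$$w_n\to\Gamma(t_1),\quad t_1\in(s,2s),\qquad w_n'\to\Gamma(t_2),\quad t_2\in(6s,7s).$$

For large $n$, a shortest $D$-path from $w_n$ to $Y$ lies in $\Omega$ and ends on $\Gamma$, at a point tending to $\Gamma(t_1)$. Along this path,
$$f_n\le nD(w_n,Y)+1\le f_n(w_n)+3 .$$
So its $D_n$-length tends to zero. The same holds for $w_n'$, and hence
$$D_n(w_n,w_n')\le t_2-t_1+o(1).$$

Since $\sigma_n$ is almost optimal and $f_n\ge0$, its part between $w_n$ and $w_n'$ has $D$-length at most $t_2-t_1+o(1)$. The limit of these parts is a geodesic from $\Gamma(t_1)$ to $\Gamma(t_2)$, so it is $\Gamma[t_1,t_2]$.

In particular, $\sigma_n$ contains points converging to $\Gamma(3s)$ and to $\Gamma(5s)$. By (C3), for large $n$ a $D$-geodesic between these two points passes through $b$ and stays in $N_+$, where $f_n=0$. Substituting it into $\sigma_n$ gives a path through $b$ that is no longer than $\sigma_n$. This contradiction proves the claim.

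**Step 3: the selected gates.** Let $f=f_n$ be given by the claim, so that $c$ is gated for $h+f$. Consider a crossing of $c$ contained in $\Gamma$, with endpoints $u,v$. Its length is $D_n(u,v)=D(u,v)$. By (3.1), one of the selected gates $g$ satisfies $D(u,g)+D(g,v)\le D(u,v)$. By uniqueness, $g$ lies on that crossing.

Now follow $\Gamma$ from $x$ in each direction until it first meets $C_c^+$. Each of these two arcs lies in $O_c$ and contains a crossing, and the two crossings are disjoint. So they contain one gate each, which proves the lemma. ∎

## 4. Counting the cells that can be gated

From now on, fix $0<\alpha<\beta<\theta<2$. We consider two kinds of links, each with an open disc $V$.

- **(I)** The link is $(\mathbb C,z_1,z_2)$ with $z_1\ne z_2$ fixed. The disc $V$ is fixed, has diameter less than $1$, and its closure avoids $z_1,z_2$.
- **(II)** The link is that of the cell $(0,1,\eta)$, on the event that this cell is gated, with $\eta$ random as in §3.2. We take $V=B(0,\eta)$ and write $\tau$ for the type of this cell.

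A point $x$ of a path $P$ is *rich* if $\dim_{\mathcal H}(P\cap B(x,r))>\theta$ for all $r>0$. The rich points form a closed set, and the remaining points have dimension at most $\theta$.

Let $R_m$ be the event that the link has a geodesic $P$ and a probability measure $\nu$ such that

- $\operatorname{supp}\nu$ consists of rich points of $P$ at distance at least $1/m$ from $\mathbb C\setminus V$;
- $\nu(B(x,r))\le mr^\theta$ for all $x$ and $r$.

These events increase with $m$. By Frostman's lemma, their union $R$ is the event that some geodesic of the link has a rich point in $V$.

Using case (II), define
$$G_*=\{\text{gated types }\tau:\ \Pi(\tau,R)>0\}.$$
For a fixed cell $c$, almost surely, $\tau_c\in G_*$ whenever $c$ is gated and its link has a geodesic with a rich point in the interior of $K_c$. By (G3), the same holds for $h+f$, for any fixed $f\in C_c^\infty$.

### 4.1. A likely event in an annulus

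Put
$$\mathbf K=\{1/3\le|w|\le2\},\qquad\mathbf A=\{1/4<|w|<3\},\qquad\ell=\tfrac14D(\mathbf K,\partial\mathbf A).$$
Let $\mathcal K$ be the set of geodesics $\Gamma:[-\ell,\ell]\to\mathbb C$ with $\Gamma(0)\in\mathbf K$. It is compact in the uniform topology.

Let $\mathcal F$ be a non-empty finite family of rational modifications with closed discs in $\mathbf A$. Let $M>0$, and let $G$ be a measurable set of types. Define $H(G)$ as the event that

1. $(h,f)_\nabla\le M$ for all $(c,f)\in\mathcal F$;
2. every $\Gamma\in\mathcal K$ for which $\Gamma(0)$ is rich is captured by some $(c,f)\in\mathcal F$ with
$$\tau_c(h+f)\in G\qquad\text{and}\qquad D(\Gamma(0),w)<\ell\quad\text{for all }w\in\overline{O_c}.$$

Any path that starts in $\mathbf K$ and has length at most $3\ell$ stays in $\mathbf A$. Therefore $H(G)$ is determined by $h|_{\mathbf A}$ modulo constants. We shall use the following consequence.

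> **(4.1)** Suppose that $H(G)$ holds and $\overline{\mathbf A}\subset U\setminus\{a_0,b_0\}$. If a geodesic $P$ of the link $(U,a_0,b_0)$ has a rich point in $\mathbf K$, then some $(c,f)\in\mathcal F$ with $\tau_c(h+f)\in G$ captures $P$.

Indeed, if $P(t)\in\mathbf K$ is rich, then $\Gamma=P(t+\cdot)|_{[-\ell,\ell]}$ belongs to $\mathcal K$. Take $(c,f)$ from condition 2. If $P(t')\in\overline{O_c}$, then $|t-t'|=D(P(t),P(t');U)<\ell$. So $P\cap\overline{O_c}\subset\Gamma$, and $(c,f)$ captures $P$.

**Lemma 4.1.** *For every $p<1$ there are $\mathcal F$, $M$ and $\kappa>0$ such that $\mathbb P(H(G))\ge p$ whenever $\pi(G_*\setminus G)\le\kappa$.*

*Proof.* We first show that, almost surely, condition 2 holds with $G=G_*$ for some finite family.

By (C1), each $\Gamma\in\mathcal K$ has a neighborhood whose members $\Gamma'$ contain $\Gamma[-\ell/2,\ell/2]$ and satisfy $D(\Gamma'(0),\Gamma(0))<\ell/4$. Such a $\Gamma'$ has $\Gamma'(0)\in\Gamma[-\ell/4,\ell/4]$. Cover $\mathcal K$ by finitely many of these neighborhoods, with centers $\Gamma_j$.

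If $\Gamma_j[-\ell/4,\ell/4]$ contains a rich point of $\Gamma_j$, choose one and call it $x_j$. Lemma 3.2 gives a rational modification $(c_j,f_j)$ capturing $\Gamma_j$, with $\overline{O_{c_j}}$ inside the open $D$-ball of radius $\ell/4$ about $x_j$. For $h+f_j$, the arc between the gates is a geodesic of the link of $c_j$, with the rich point $x_j$ inside the core. There are countably many rational modifications, so $\tau_{c_j}(h+f_j)\in G_*$ almost surely.

Now let $\Gamma'$ be in the neighborhood of $\Gamma_j$, with $\Gamma'(0)$ rich. The two paths coincide near $\Gamma'(0)$, so $x_j$ is defined. Moreover,
$$\Gamma'\cap\overline{O_{c_j}}\subset\Gamma_j[-\ell/2,\ell/2],$$
and every point of $\overline{O_{c_j}}$ is within $D$-distance $3\ell/4$ of $\Gamma'(0)$. Thus $(c_j,f_j)$ satisfies condition 2 for $\Gamma'$.

By countability, we can choose a deterministic finite $\mathcal F$, and then $M$, such that $\mathbb P(H(G_*))>p$. For each $(c,f)\in\mathcal F$, the law of $\tau_c(h+f)$ is absolutely continuous with respect to $\pi$, by (G3). Removing a set of sufficiently small $\pi$-measure from $G_*$ therefore keeps the probability at least $p$. ∎

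### 4.2. Attainable cells

Set $\delta=\theta^2/2000$ and take $p_1$ from (G4). Fix $\mathcal F,M,\kappa$ from Lemma 4.1 with $p=(1+p_1)/2$. In this subsection $G$ is any measurable set with $\pi(G_*\setminus G)\le\kappa$. No constant depends on $G$.

For a cell $c$, let $\mathcal F_c$ be the set of functions $f$ such that $(c,f)$ is the image of an element of $\mathcal F$ under some map $w\mapsto z+2^{-k}w$. Then $|\mathcal F_c|\le|\mathcal F|$. The Dirichlet norms of these functions are uniformly bounded, by scale invariance.

In case (I) or (II), call $c$ *attainable* if $\overline{O_c}\subset V$ and some $f\in\mathcal F_c$ satisfies:

- $(h,f)_\nabla\le M$;
- $(c,f)$ captures a geodesic of the link;
- $\tau_c(h+f)\in G$.

Such an $f$ is a *witness*.

**Lemma 4.2.** *There is $c_1>0$ with the following property. Let $c$ be a fixed cell. Let $\mathcal E$ be an event such that $h+f\in\mathcal E$ whenever $h\in\mathcal E$ and $f$ is a witness for $c$. Then*
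$$\mathbb P(c\text{ is on the link},\ \tau_c\in G,\ \mathcal E)\ge c_1\,\mathbb P(c\text{ is attainable},\ \mathcal E).$$

*Proof.* If $h\in\mathcal E$ and $f$ is a witness, then $h+f$ belongs to the event on the left, by (3.3). In case (II), note that $f$ is supported in $V$, so it does not change the endpoints of the link. By (G3), the left side is at least
$$e^{-M-(f,f)_\nabla/2}\,\mathbb P(f\text{ is a witness},\ \mathcal E).$$
Average over $f\in\mathcal F_c$. ∎

Let $\Lambda_n$ be the set of shapes $(2^{-k}\rho_0,\eta_0)$, where $\delta n\le k<n$ and $(\rho_0,\eta_0)$ is the shape of a cell of $\mathcal F$. Then $|\Lambda_n|\le n|\mathcal F|$, and all radii in $\Lambda_n$ are at most $2^{-\delta n}$.

**Proposition 4.3.** *There are $c_2,C>0$ and events $B_n=B_n(G)$ with $\mathbb P(B_n)\le Ce^{-n}$ such that the following holds for $n\ge n_0(m)$. Almost surely on $R_m\setminus B_n$,*
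$$\sum_{(\rho,\eta')\in\Lambda_n}\rho^{\theta-2}\,\big|\{y:(y,\rho,\eta')\text{ is attainable}\}\big|\ge\frac{c_2}{m}. \tag{4.2}$$

*Proof.* **Step 1: most scales are good.** Let $H(z,k)$ be the event $H(G)$ for the field $h(z+2^{-k}\cdot)$. Let $H^*(z,k)$ be the event that $H(z',k)$ holds for at least half, in area, of the points $z'\in B(z,2^{-k}/100)$. By Markov's inequality, $H^*(z,k)$ has probability at least $p_1$. It is determined by $h$ modulo constants on the annulus in (G4).

Take a fixed unit disc containing $V$ (the disc $\mathbb D$ in case (II)), and a $2^{-n}/100$-dense subset of it with $O(4^n)$ points. Let $B_n$ be the event that, for some point $z$ of this subset, $H^*(z,k)$ fails for more than $\delta n$ values of $k<n$. By (G4),
$$\mathbb P(B_n)\lesssim4^ne^{-3n}\le e^{-n}.$$

**Step 2: many scales contain rich points.** On $R_m$, take $P$ and $\nu$ as in its definition. For $x\in\operatorname{supp}\nu$, put
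$$b_k(x)=\log\frac{\nu(B(x,2^{-k}))}{\nu(B(x,2^{-k-1}))}\ge0.$$
Partition the plane into squares $Q$ of side $2^{-k-2}$. For $x\in Q$, the smaller ball contains $Q$, and the larger one lies in the $9\times9$ block of squares centered at $Q$. Hence
$$\int b_k^2\,d\nu\le\int e^{b_k}\,d\nu\le81 .$$
So the set $X=\{x:\sum_{0\le k<n}b_k(x)^2\le162n\}$ has $\nu(X)\ge1/2$.

Since $V$ has diameter less than $1$, for large $n$ we have
$$\sum_{0\le k<n}b_k(x)=-\log\nu(B(x,2^{-n}))\ge\theta n/2 .$$
By the Cauchy–Schwarz inequality, each $x\in X$ has $b_k(x)>0$ for at least $\theta^2n/648>3\delta n$ values of $k<n$. For each such $k$, the annulus $\{2^{-k-1}\le|w-x|<2^{-k}\}$ contains a rich point of $P$.

**Step 3: counting.** Let $S_k$ be the set of $z'$ such that $H(z',k)$ holds, $z'+2^{-k}\mathbf K$ contains a rich point of $P$, and $z'+2^{-k}\overline{\mathbf A}\subset V$. Assume that $B_n$ fails and that $4\cdot2^{-\delta n}<1/m$.

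Given $x\in X$, choose $z$ from Step 1 within distance $2^{-n}/100$ of $x$. By Steps 1 and 2, for large $n$ there is $k\in[\delta n,n)$ such that $b_k(x)>0$ and $H^*(z,k)$ holds. At least half of $B(z,2^{-k}/100)$ then lies in $S_k$. Thus
$$4^k\,|S_k\cap B(x,2^{-k})|\gtrsim1.$$
Sum over $k$ and integrate against $\nu$ on $X$. This gives
$$1\lesssim\sum_{\delta n\le k<n}4^k\int_{S_k}\nu(B(z',2^{-k}))\,dz'\le m\sum_{\delta n\le k<n}2^{k(2-\theta)}|S_k|.$$

By (4.1), for almost every $z'\in S_k$, the map $w\mapsto z'+2^{-k}w$ sends some cell of $\mathcal F$ to an attainable cell. For a given element of $\mathcal F$, the center of this image is a translate of $z'$, and its radius is at most $2^{-k}$. Each shape arises from at most $|\mathcal F|$ pairs consisting of a scale $k$ and an element of $\mathcal F$. This proves (4.2). ∎

## 5. Fourier decay inside a gated cell

We work in case (II) and prove the following.

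**Proposition 5.1.** *There are $p_0>0$ and a measurable set $G\subset G_*$ with $\pi(G_*\setminus G)\le\kappa$ such that, for $\pi$-almost every $\tau\in G$, the trace of a cell of type $\tau$ is $\alpha$-admissible with $\Pi(\tau,\cdot)$-probability at least $p_0$.*

### 5.1. The offspring law

Let $n$ be a large integer, chosen below. Independently of everything else, choose a uniform shape $(\rho,\eta')\in\Lambda_n$ and a uniform translate of the lattice $3\rho\mathbb Z^2$. The *candidates* are the cells of this shape, centered on the translated lattice, whose closed discs lie in $V$. The *children* are the candidates that are on the link. Their number is bounded in terms of $n$.

Repeat this construction in each child, using its field $g_c$ and fresh auxiliary randomness.

Apply Lemma 3.1 to the candidates, with $U=\mathbb D$. By part 1, the $\sigma$-field $\mathscr G$ determines the type $\tau$ of the parent and all the relations (3.2). It therefore determines the children and their types. By part 2, given $\mathscr G$, the fields of the children are independent with laws $\Pi(\tau_c,\cdot)$.

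By induction, the descendants form a multi-type branching process as in §2. Its limit set lies in the trace of the root. Indeed, traces are nested, each contains its gates, and the trace of the root is closed in $\mathbb D$.

**Lemma 5.2.** *Let $c$ be a fixed cell. On the event that $\overline{O_c}\subset V$ and $c$ is on the link, the joint law of $(\tau,\tau_c)$ is absolutely continuous with respect to $\pi\otimes\pi$.*

*Proof.* Condition on $\eta$. By (G2), the joint law of the parent's collar field and $g_c$ is absolutely continuous with respect to the product of their laws.

We claim that, given these two fields, the law of the parent's length $L_0$ on the stated event is absolutely continuous with respect to Lebesgue measure. Take a smooth $\varphi\ge0$, supported in $V\setminus\overline{O_c}$, that equals $1$ on an annulus surrounding $\overline{O_c}$. Write $h=h'+X\varphi$, where $X$ is a non-degenerate Gaussian variable independent of $h'$. The two conditioned fields are functions of $h'$.

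Let $L(t)$ be the length of the link for $h'+t\varphi$. By (M3), this function is non-decreasing and locally Lipschitz.

Suppose that $c$ is on the link for $h'+t\varphi$. Then there are paths from $a_0$ to $b_0$ through a gate of $c$ whose lengths tend to $L(t)$. Each crosses the annulus where $\varphi=1$, and has length at least some $d(t)>0$ there. Hence
$$L(t-\varepsilon)\le L(t)-(1-e^{-\xi\varepsilon})\,d(t).$$
So $L'(t)>0$ for almost every such $t$. For a Lebesgue-null set $N$, we have $\int_{L^{-1}(N)}L'(t)\,dt=0$. The set of such $t$ with $L(t)\in N$ is therefore null, which proves the claim.

It follows that the joint law of $(\tau,\tau_c)$ on the event is absolutely continuous with respect to $\pi'\otimes\pi$, for some $\sigma$-finite measure $\pi'$. Its first marginal is dominated by $\pi$, so we may take $\pi'=\pi$. ∎

For each shape $(\rho,\eta')\in\Lambda_n$, the mean measure of the children of a parent of type $\tau$ is
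$$\frac1{9\rho^2|\Lambda_n|}\,\mathbb P\big(\overline{O_c}\subset V,\ c\text{ is on the link},\ \tau_c\in d\tau'\,\big|\,\tau\big)\,dy,\qquad c=(y,\rho,\eta'). \tag{5.1}$$
By Lemma 5.2, for $\pi$-almost every $\tau$, the total mean measure has a density $k_\tau(y,\rho,\tau')$ with respect to the product of Lebesgue measure, counting measure and $\pi$. We choose it jointly measurable in all variables.

### 5.2. Conclusion of Proposition 5.1

For a measurable set $G$ of types, put
$$Z_G(\tau)=\sum_\rho\rho^\beta\int\!\!\int_Gk_\tau(y,\rho,\tau')\,\pi(d\tau')\,dy.$$

**Step 1: a uniform growth bound.** By the definition of $G_*$, we can choose $m$ such that
$$\pi\{\tau\in G_*:\ \Pi(\tau,R_m)<2/m\}\le\kappa/4 .$$
Let $G$ satisfy $\pi(G_*\setminus G)\le\kappa$. By Markov's inequality,
$$\pi\{\tau:\ \mathbb P(B_n(G)\mid\tau)>1/m\}\le Cme^{-n}.$$

Adding a witness changes neither the parent's collar field nor, by (3.3), its length. So it does not change $\tau$, and Lemma 4.2 applies to every event determined by $\tau$. In other words, that lemma holds conditionally on $\tau$.

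Combine this with (5.1) and (4.2), and use $\rho^{\beta-\theta}\ge2^{(\theta-\beta)\delta n}$. For almost every $\tau$, we obtain
$$Z_G(\tau)\ge\frac{c_1c_2}{9mn|\mathcal F|}\,2^{(\theta-\beta)\delta n}\;\mathbb P\big(R_m\setminus B_n(G)\,\big|\,\tau\big).$$
Outside the two exceptional sets of types above, the last probability is at least $1/m$ for $\tau\in G_*$. We can therefore fix $n$, independently of $G$, so large that
$$\pi(G_*\setminus G)\le\kappa\quad\Longrightarrow\quad\pi\{\tau\in G_*:Z_G(\tau)<1\}\le\kappa/2. \tag{5.2}$$

**Step 2: a self-consistent set of types.** Translation is continuous in $L^1$. So, for almost every $\tau$, the $L^1$-modulus of continuity of $k_\tau$ in $y$ tends to zero. By Egorov's theorem, this convergence is uniform on a set $G_0\subset G_*$ with $\pi(G_*\setminus G_0)\le\kappa/2$. We also exclude from $G_0$ the null set where $k_\tau$ fails to be the density of the mean measure.

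Define recursively
$$G_{j+1}=\{\tau\in G_0:\ Z_{G_j}(\tau)\ge1\}.$$
These sets decrease, since $Z_G$ is increasing in $G$. By (5.2) and induction, $\pi(G_*\setminus G_j)\le\kappa$ for all $j$.

Let $G=\bigcap_jG_j$. Then $\pi(G_*\setminus G)\le\kappa$, and dominated convergence gives
$$Z_G(\tau)=\lim_jZ_{G_j}(\tau)\ge1\qquad(\tau\in G).$$

Keep only the children with types in $G$. This does not increase the $L^1$-modulus of continuity, so both hypotheses of Proposition 2.1 hold. That proposition proves Proposition 5.1. ∎

## 6. Proof of Theorem 1.1

Fix $G$ and $p_0$ from Proposition 5.1. The integer $n$ is again a free parameter.

**Step 1: fixed endpoints.** Consider case (I). By (M1), the trace of the link is almost surely the unique geodesic $P$ from $z_1$ to $z_2$. Fix $m$ and put
$$E=R_m\cap\{P\cap V\text{ is not }\alpha\text{-admissible}\}.$$
We show that $\mathbb P(E)=0$.

For a cell $c$ with $\overline{O_c}\subset V$, define
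$$\mathcal E_c=\{(P\cap V)\setminus\overline{O_c}\text{ is not }\alpha\text{-admissible}\},$$
$$E_c=\mathcal E_c\cap\{P\cap\overline{O_c}\text{ is }\alpha\text{-admissible}\}.$$

Apply Lemma 3.1 to the single cell $c$, with $U=\mathbb C$. The $\sigma$-field $\mathscr G$ determines $P\setminus\overline{O_c}$, the type $\tau_c$, and whether $c$ is on the link. If $c$ is on the link, its trace lies in $P$. Proposition 5.1 therefore gives
$$\mathbb P(E_c)\ge p_0\,\mathbb P(c\text{ is on the link},\ \tau_c\in G,\ \mathcal E_c).$$

If $f$ is a witness, then $P$ is a geodesic for $h+f$, by (3.3). It is the only one, since $f\ge0$ and the distance between $z_1$ and $z_2$ is unchanged. So Lemma 4.2 applies to $\mathcal E_c$. As $E\subset\mathcal E_c$, we get
$$\mathbb P(E_c)\ge p_0c_1\,\mathbb P(c\text{ is attainable},\ E). \tag{6.1}$$

The events $E_c$ and $E_{c'}$ are disjoint whenever the closed discs of $c$ and $c'$ are disjoint. Hence, for a fixed shape, the centers $y$ for which $E_{(y,\rho,\eta')}$ occurs form a set of diameter at most $2\rho$. This set has area at most $16\rho^2$.

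Multiply (6.1) by $\rho^{-2}$, integrate over the centers, and sum over $\Lambda_n$. By (4.2) and the bound $\rho^{-\theta}\ge2^{\theta\delta n}$, for all large $n$ we find
$$16\,n|\mathcal F|\ \ge\ \frac{p_0c_1c_2}{m}\;2^{\theta\delta n}\big(\mathbb P(E)-Ce^{-n}\big).$$
Letting $n\to\infty$ gives $\mathbb P(E)=0$.

Now take the union over $m$, over rational $z_1,z_2$, and over discs $V$ with rational center and radius. Almost surely, for all these choices,
$$P\text{ has a rich point in }V\quad\Longrightarrow\quad P\cap V\text{ is }\alpha\text{-admissible}. \tag{6.2}$$

**Step 2: all geodesics.** Let $\Gamma$ be any geodesic with $\dim_{\mathcal H}\Gamma>\theta$. Its rich points have dimension greater than $\theta$, so one of them, say $x$, is not an endpoint.

By (C3), some geodesic $P$ between rational points contains an arc of $\Gamma$ having $x$ in its interior. Both paths are simple. So there is a small rational disc $V\ni x$, with closure avoiding the endpoints of $P$, such that
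$$P\cap V=\Gamma\cap V .$$
By (6.2), $\Gamma$ is $\alpha$-admissible.

This holds almost surely for all rational $0<\alpha<\theta<2$ at once. Thus $\dim_{\mathcal F}\Gamma\ge\dim_{\mathcal H}\Gamma$ for every geodesic $\Gamma$. The reverse inequality holds for every Borel set, and Theorem 1.1 follows. ∎

## References

[BK25] M. Bhatia, K. Kavvadias, *Strong confluence of geodesics in Liouville quantum gravity*, arXiv:2512.09219.

[BK26] M. Bhatia, K. Kavvadias, *Uniformity of extremal behaviour along geodesics in Liouville quantum gravity*, arXiv:2608.22693.

[Blu96] C. Bluhm, *Random recursive construction of Salem sets*, Ark. Mat. 34 (1996).

[CFLQ25] Y. Chen, X. Fu, Z. Lin, Y. Qiu, *Salem properties of Dvoretzky random coverings*, arXiv preprint, 2025.

[CHQW24] X. Chen, Y. Han, Y. Qiu, Z. Wang, *Harmonic analysis of Mandelbrot cascades – in the context of vector-valued martingales*, arXiv preprint, 2024.

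[DDDF20] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

[DFGPS20] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020).

[FG22] Z. Fan, S. Goswami, *Roughness of geodesics in Liouville quantum gravity*, arXiv:2205.00676.

[FJ19] K. Falconer, X. Jin, *Exact dimensionality and projection properties of Gaussian multiplicative chaos measures*, Trans. Amer. Math. Soc. 372 (2019).

[FS18] J. Fraser, T. Sahlsten, *On the Fourier analytic structure of the Brownian graph*, Anal. PDE 11 (2018).

[GM20] E. Gwynne, J. Miller, *Local metrics of the Gaussian free field*, Ann. Inst. Fourier 70 (2020).

[GM21] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).

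[GPS22] E. Gwynne, J. Pfeffer, S. Sheffield, *Geodesics and metric ball boundaries in Liouville quantum gravity*, Probab. Theory Related Fields 182 (2022).

[GV23] C. Garban, V. Vargas, *Harmonic analysis of Gaussian multiplicative chaos on the circle*, arXiv:2311.04027.

[Kah85] J.-P. Kahane, *Some random series of functions*, 2nd ed., Cambridge University Press, 1985.

[Kah93] J.-P. Kahane, *Fractals and random measures*, Bull. Sci. Math. 117 (1993).

[Kes63] H. Kesten, *On the number of self-avoiding walks*, J. Math. Phys. 4 (1963).

[LQT25] Z. Lin, Y. Qiu, M. Tan, *Harmonic analysis of multiplicative chaos, Part II*, arXiv:2505.03298.

[MQ20] J. Miller, W. Qian, *The geodesics in Liouville quantum gravity are not Schramm–Loewner evolutions*, Probab. Theory Related Fields 177 (2020).

[OV26] M.-A. Orsoni, W. Verreault, *Fourier decay of Gaussian multiplicative chaos and boundary geometry*, arXiv:2609.11761.

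[Pis16] G. Pisier, *Martingales in Banach spaces*, Cambridge University Press, 2016.

[SS18] P. Shmerkin, V. Suomala, *Spatially independent martingales, intersections, and applications*, Mem. Amer. Math. Soc. 251 (2018).
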